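\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Ee}{\mathbf E}
\newcommand{\nn}{\mathbf n}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title[Transience of favourite points]{\bfseries Transience of favourite points for recurrent Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the favourite sites of simple random walk, with visits counted per unit of degree, tend to infinity on every infinite recurrent graph. This is a case of a theorem for recurrent Markov processes with local times, reversible or not, whose hypothesis and rate of escape both have optimal exponents. For self-similar diffusions and jump processes on fractals, the logarithmic escape exponent is shown to be the reciprocal of a Gaussian persistence exponent.
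\end{abstract}
\maketitle

\section{Introduction and Setting}

A favourite point (or most visited site) of a process is a point at which its local time is largest. The notion goes back to Erd\H os and R\'ev\'esz \cite{ER} and to Bass and Griffin \cite{BG}. In this paper we show that favourite points tend to infinity for a very wide class of recurrent processes, and we determine how slowly they can do so.

The model result concerns the integers. Write $\F(t)$ for the set of favourite points at time $t$.

\begin{proposition}\label{p:known}
For simple random walk on $\Z$, almost surely,
\[
\liminf_{n\to\infty}\frac{d(0,\F(n))}{n^{1/2}(\log n)^{-\gamma}}=
\begin{cases}\infty,&\gamma>1,\\ 0,&\gamma\le1.\end{cases}
\]
\end{proposition}

Thus the favourite points are transient, although the walk is recurrent. This was discovered by Bass and Griffin \cite{BG}, who treated $\gamma>11$ and $\gamma<1$. The case $\gamma=1$ is due to Lifshits and Shi \cite{LS}, and the proof for all $\gamma>1$ to Bass \cite{Ba}. Transience has also been proved for symmetric stable processes \cite{BES}, for some other symmetric L\'evy processes \cite{Ma}, for planar random walk \cite{DPRZ} and for Sinai's walk \cite{HS1}. See \cite{ST} and \cite[Chapter 11]{MR} for surveys.

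Much less is known on general state spaces. Eisenbaum and Khoshnevisan \cite{EKh} showed that points are polar for the favourite site in a class of symmetric Markov processes. In the other direction, the most visited sites of certain null recurrent walks on trees are tight \cite{HS2}, or even stay in a finite set \cite{CRH}. In those examples visits are counted without reference to the invariant measure, which is far from uniform. We use the standard local time, the density of the occupation measure with respect to the invariant measure. On a regular graph the two conventions give the same favourite points. To our knowledge, the following has remained open even for regular graphs.

\begin{question}
Are the favourite points transient for simple random walk on every infinite recurrent graph? What is needed for a general recurrent Markov process, and what is the rate of escape?
\end{question}

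We work with a Markov process $X$ on a space $M$ with at least two points, of one of the following two kinds. Let $T_y:=\inf\{t>0:X_t=y\}$.
\begin{itemize}
\item[(D)] $X$ is an irreducible recurrent discrete time chain on a countable set, with invariant measure $\mu$. Its local times are $L^x_t:=\mu(x)^{-1}\#\{0\le n<t:X_n=x\}$, $t\in\Z_+$.
\item[(C)] $X$ is a conservative Hunt process on a locally compact separable metric space, each point is regular for itself, and $\Pp^x(T_y<\infty)=1$ for all $x,y$. We write $L^x$ for the continuous local time at $x$. If $M$ is uncountable, we assume that $(x,t)\mapsto L^x_t$ is continuous.
\end{itemize}
In case (D) the ratio ergodic theorem gives
\begin{equation}\label{e:norm}
\lim_{t\to\infty}L^x_t/L^y_t=1\quad\text{a.s.},\qquad x,y\in M.
\end{equation}
In case (C) we choose the multiplicative constants in the local times so that \eqref{e:norm} holds; see Section \ref{s:exc}. Put
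\[
\F(t):=\{x:L^x_t\ge L^y_t\text{ for all }y\in M\},\qquad \kappa(x,y):=\Ee^xL^x_{T_y}\quad(x\ne y),
\]
and $\kappa(x,x):=0$. The function $\kappa$ is a metric. For a random walk on a network it is the effective resistance. Unless stated otherwise, $X$ starts from a fixed point $o$, and we write
\[
\kappa(x):=\kappa(o,x),\qquad \K:=\{\kappa(x):x\in M\}.
\]

\begin{theorem}\label{t:graph}{\bf[Random walks on graphs]}
Let $X$ be simple random walk on an infinite, connected, locally finite graph with graph distance $d$, and let $\mu(x):=\deg(x)$.
\begin{itemize}
\item[(1)] If the graph is recurrent or has bounded degrees, then $d(o,\F(n))\to\infty$ a.s. In particular, the most visited vertices tend to infinity on every infinite connected regular graph.
\item[(2)] If the graph is recurrent and has bounded degrees, and $\gamma>1$, then a.s. $d(o,\F(n))\ge (L^o_n)^{1/2}(\log L^o_n)^{-\gamma}$ for all large $n$.
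\end{itemize}
\end{theorem}

In the general theorem we measure the size of a set $A$ containing a point $y$ by Talagrand's functional \cite{Ta},
\[
w_y(A):=\inf\,\sup_{x\in A}\sum_{n\ge0}2^{n/2}\kappa(x,A_n)^{1/2}.
\]
The infimum is over non-empty sets $A_n\subset A$ with $A_0=\{y\}$ and $|A_n|\le2^{2^n}$. For example, $w_0([0,s])^2\asymp s$ on the line.

\begin{theorem}\label{t:main}{\bf[General Markov processes]}
Let $X$ be as in {\rm(D)} or {\rm(C)}.
\begin{itemize}
\item[(1)] Suppose that, for some $\theta<2$, the set $\K$ meets $[s,s^\theta]$ for all large $s$. Then for every finite set $A$, a.s. $\F(t)\cap A=\emptyset$ for all large $t$. This is false for $\theta=2$.
\item[(2)] Suppose that $\K$ meets every sufficiently long interval in $[0,\infty)$, and in case {\rm(D)} that $\inf\mu>0$. Let $(A_r)_{r\ge0}$ be increasing sets containing $o$ such that $w_o(A_r)^2=O(r(\log r)^{-\gamma})$ as $r\to\infty$, for some $\gamma>2$. Then a.s.
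\[
\F(t)\cap A_{L^o_t}=\emptyset\quad\text{for all large }t.
\]
This is false for $\gamma=2$.
\item[(3)] In case {\rm(C)}, if $\inf_{x\ne o}\kappa(x)=0$, then a.s. $o\notin\F(t)$ for all $t>0$.
\end{itemize}
\end{theorem}

With heat kernel estimates the rate can be identified.

\begin{assumption}\label{a:hk}
$(M,d)$ is a connected metric space whose closed balls are compact, and $\mu(B(x,r))\asymp r^\alpha$ for all $x\in M$ and $r>0$. The process $X$ is a conservative $\mu$-symmetric Hunt process with a continuous transition density $p$. For some $\beta>\alpha>0$ and all $t,x,y$,
\begin{gather*}
p(t,x,y)\le C\big(t^{-\alpha/\beta}\wedge t\,d(x,y)^{-\alpha-\beta}\big),\\
p(t,x,y)\ge c\,t^{-\alpha/\beta}\quad\text{if }d(x,y)\le c\,t^{1/\beta}.
\end{gather*}
\end{assumption}

This covers stable-like processes on $\alpha$-sets with $\beta>\alpha$ \cite{CK,KKW}, and Brownian motion on the unbounded Sierpi\'nski gasket and carpet \cite{BP,BB}. Such processes are of type (C). Let $\eta$ be the continuous centred Gaussian field with covariance $2\,\Ee^xL^y_{T_o}$, that is, the free field pinned at $o$. Define
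\begin{gather*}
q(a,b):=\Pp\big(\eta(x)\le0\text{ whenever }a\le d(o,x)\le b\big),\\
\chi_-:=\liminf_{T\to\infty}\,\inf_{a\ge1}\frac{-\log q(a,ae^T)}{T},\qquad
\chi_+:=\limsup_{T\to\infty}\,\sup_{a\ge1}\frac{-\log q(a,ae^T)}{T}.
\end{gather*}
We call $X$ self-similar at $o$ if, for some $\lambda>1$, there is a bijection $\psi$ of $M$ which fixes $o$, multiplies $d$ by $\lambda$ and $\mu$ by $\lambda^\alpha$, and satisfies $p(\lambda^\beta t,\psi x,\psi y)=\lambda^{-\alpha}p(t,x,y)$.

\begin{theorem}\label{t:frac}{\bf[Diffusions and jump processes on $\alpha$-sets]}
Under Assumption $\ref{a:hk}$ the following hold.
\begin{itemize}
\item[(1)] $(\beta-\alpha)/2\le\chi_-\le\chi_+<\infty$. If $X$ is self-similar at $o$, then $\chi_-=\chi_+$.
\item[(2)] Almost surely,
\[
\liminf_{t\to\infty}\frac{d(o,\F(t))}{t^{1/\beta}(\log t)^{-\gamma}}=
\begin{cases}\infty,&\gamma>1/\chi_-,\\0,&\gamma<1/\chi_+.\end{cases}
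\]
\end{itemize}
\end{theorem}

For Brownian motion on the unbounded gasket, started at the origin, there is therefore a critical exponent, and it lies in $(0,2\log2/\log(5/3)]$. We do not compute its numerical value. For linear Brownian motion $\chi_\pm=1$, in agreement with Proposition \ref{p:known}.

The proofs in \cite{BG,BES,Ba,Ma} rest on Ray--Knight theorems and on the structure of the line. We use instead that, for every recurrent process, the local times of an excursion from $o$ are no more correlated than those of a Brownian excursion at the points $\kappa(x)$. This is Lemma \ref{l:cov}. Slepian's lemma then makes the half-line the worst case at the Gaussian level, and a Lindeberg interpolation with multiplicative error carries the bound back to local times.

Several ingredients have precedents. Gaussian persistence and Slepian's lemma were brought to this subject in \cite{BES}. From Bass \cite{Ba} we take the use of a square root barrier to control a whole interval of inverse local times, and the two-case argument for passing to real time in Section \ref{s:esc}. The metric and the Gaussian field attached to a non-symmetric process were studied by Eisenbaum and Kaspi \cite{EKa}. Smooth interpolation is a standard way to compare maxima; see for instance \cite{CCK}. The appendix uses arguments of Kim, Kumagai and Wang \cite{KKW}.

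Section \ref{s:lt} collects estimates for local times, and Section \ref{s:gauss} contains the Gaussian comparison. The positive statements of Theorems \ref{t:graph} and \ref{t:main} are proved in Section \ref{s:trans}, and Theorem \ref{t:frac} in Section \ref{s:frac}. Section \ref{s:ex} gives the examples for $\theta=2$ and $\gamma=2$. Consequences of the heat kernel bounds are checked in Appendix \ref{s:app}.

The letters $c,C$ denote positive constants which may vary between occurrences. They never depend on the parameters $N,R,k$ below. We write $f\asymp g$ when $cg\le f\le Cg$.

\section{Excursion Estimates and Their Consequences}\label{s:lt}

\subsection{Excursions and covariances}\label{s:exc}
Put $h(x):=1/\mu(x)$ in case (D) and $h(x):=0$ in case (C). Let $x\ne y$. Under $\Pp^x$, the variable $L^x_{T_y}$ is exponential in case (C), and is $h(x)$ times a geometric variable on $\{1,2,\dots\}$ in case (D). Hence $0<\kappa(x,y)<\infty$, and
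\begin{equation}\label{e:mom0}
h(x)\le\kappa(x,y),\qquad \Ee^x(L^x_{T_y})^k\le k!\,\kappa(x,y)^k\quad(k\ge1).
\end{equation}
Successive round trips from $x$ to $y$ and back are i.i.d. By the law of large numbers,
\[
L^z_t/L^x_t\to\big(\Ee^xL^z_{T_y}+\Ee^yL^z_{T_x}\big)/\kappa(x,y)\quad\text{a.s.}
\]
For $z=y$ the limit is finite and positive, so \eqref{e:norm} can be arranged. It then follows that $\kappa(x,y)=\Ee^xL^z_{T_y}+\Ee^yL^z_{T_x}$ for every $z$. Thus $\kappa$ is symmetric, and the strong Markov property gives the triangle inequality.

Let $\nn_x$ be the excursion measure at $x$. In case (C) it is It\^o's measure for the local time $L^x$. In case (D) it is $\mu(x)$ times the law of the chain up to its first return to $x$. We write $L^y$ for the total local time of an excursion at $y$. We have $\nn_x(\text{hit }y)=1/\kappa(x,y)$, and given that $y$ is hit, $L^y$ has the law of $L^y_{T_x}$ under $\Pp^y$. Therefore
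\begin{equation}\label{e:mom}
\nn_x(L^y)=1,\qquad \nn_x\big((L^y)^k\big)\le k!\,\kappa(x,y)^{k-1}\quad(k\ge2).
\end{equation}
Set $\nn:=\nn_o$ and $\Gamma(x,y):=\nn(L^xL^y)$ for $x,y\ne o$. This kernel is non-negative definite.

\begin{lemma}\label{l:cov}
For $x,y\ne o$,
\[
0\le\Gamma(x,y)\le2\big(\kappa(x)\wedge\kappa(y)\big),\qquad \Gamma(x,x)=2\kappa(x)-h(x)\ge\kappa(x).
\]
\end{lemma}

\begin{proof}
The formula for $\Gamma(x,x)$ comes from the second moment of an exponential or geometric variable. Let $x\ne y$ and $G(x,y):=\Ee^xL^y_{T_o}$. Split $L^xL^y$ according to which of the two visits comes first. The Markov property and \eqref{e:mom} give
\begin{equation}\label{e:green}
\Gamma(x,y)=G(x,y)+G(y,x).
\end{equation}
Stopping at $T_y$ shows that $G(x,y)\le\kappa(y)$. Stopping an excursion at $T_x$ shows that $1=\nn(L^y)\ge G(x,y)/\kappa(x)$. So both terms in \eqref{e:green} are at most $\kappa(x)\wedge\kappa(y)$.
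\end{proof}

In case (C) let $\tau(r):=\inf\{t:L^o_t>r\}$. In case (D) let $\tau(r)$ be the time of the $\Pi_r$-th return to $o$, where $\Pi$ is an independent Poisson process of rate $\mu(o)$. In both cases the excursions from $o$, indexed by $r$, form a Poisson point process of intensity $dr\otimes\nn$. Put
\[
\ell_r(x):=L^x_{\tau(r)}.
\]
For a finite set $Y\subset M\setminus\{o\}$, the process $(\ell_r(y))_{y\in Y}$ is compound Poisson, and its L\'evy measure is the image of $\nn$ under $(L^y)_{y\in Y}$. Moreover, $\ell_r(o)=r$ in case (C) and $\ell_r(o)=h(o)\Pi_r$ in case (D).

\subsection{Increments of local times}

\begin{lemma}\label{l:tail}
Let $S$ be a compound Poisson process whose L\'evy measure is carried by $(0,\infty)$, has first moment $1$, and has $k$-th moment at most $k!\kappa^{k-1}$ for $k\ge2$. For $u,v>0$,
\begin{align}
\Pp\Big(\sup_{r\le u}(S_r-r)>3\sqrt{u\kappa v}+2\kappa v\Big)&\le e^{-v},\label{e:up}\\
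\Pp\Big(\sup_{r\le u}(r-S_r)>2\sqrt{u\kappa v}\Big)&\le e^{-v}.\label{e:low}
\end{align}
The bound \eqref{e:up} also holds for a random walk indexed by $h\Z_+$ whose steps are non-negative, with mean $h$ and $k$-th moment at most $hk!\kappa^{k-1}$.
\end{lemma}

\begin{proof}
Expanding the exponential gives $\Ee e^{\lambda(S_r-r)}\le e^{2r\kappa\lambda^2}$ for $0\le\lambda\le1/(2\kappa)$. Doob's inequality with $\lambda=(2\kappa)^{-1}\wedge(v/(2u\kappa))^{1/2}$ yields \eqref{e:up}. Since $e^{-z}-1+z\le z^2/2$ for $z\ge0$, we also have $\Ee e^{\lambda(r-S_r)}\le e^{r\kappa\lambda^2}$ for all $\lambda\ge0$. Taking $\lambda=(v/(u\kappa))^{1/2}$ yields \eqref{e:low}.
\end{proof}

It follows that for $x\ne y$, $\kappa=\kappa(x,y)$ and any starting point,
\begin{equation}\label{e:link}
\Pp\big(\exists t:\ L^x_t\le u,\ L^y_t-L^x_t>3\sqrt{u\kappa v}+4\kappa v\big)\le3e^{-v}.
\end{equation}
Indeed, by \eqref{e:mom0} the local time at $y$ before the first visit to $x$ exceeds $2\kappa v$ with probability at most $2e^{-v}$. The rest of $L^y_t$ is at most $S_{L^x_t}$, where $S$ adds up $L^y$ over the excursions from $x$. By \eqref{e:mom}, the bound \eqref{e:up} applies to $S$.

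\begin{proposition}\label{p:chain}
Let $y\in A$, $w>w_y(A)$, $v\ge1$ and $u\ge625vw^2$. For any starting point,
\[
\Pp\Big(\exists t:\ L^y_t\le u,\ \sup_{x\in A}L^x_t>L^y_t+25w\sqrt{uv}\Big)\le5e^{-v}.
\]
\end{proposition}

\begin{proof}
Choose sets $A_n$ as in the definition of $w_y(A)$ for which all the sums are at most $w$. Apply \eqref{e:link}, with $2u$ and $2^{n+2}v$ in place of $u$ and $v$, to every pair in $A_n\times A_{n+1}$ and every $n$. The total probability of the exceptional events is at most $3\sum_n2^{3\cdot2^n}e^{-2^{n+2}v}\le5e^{-v}$. Suppose that none of them occurs.

Fix $x\in A$. Let $x_n$ be a point of $A_n$ nearest to $x$, and put $d_n:=\kappa(x_n,x_{n+1})^{1/2}$. Then $\sum_n2^{n/2}d_n\le2w$, so
\[
\sum_n\big(3\sqrt{8uv}\,2^{n/2}d_n+16v2^nd_n^2\big)\le17w\sqrt{uv}+64vw^2\le25w\sqrt{uv}\le u.
\]
By induction on $n$, whenever $L^y_t\le u$ we have $L^{x_n}_t\le L^y_t+25w\sqrt{uv}\le2u$.

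Next, $\kappa(x_n,x)\le2^{-n}w^2$. Apply \eqref{e:link} to $(x_n,x)$ with parameters $2u$ and $n$. By the Borel--Cantelli lemma, the same bound holds a.s. for $L^x_t$, for all such $t$. This settles the case of countable $A$. Otherwise we use a countable dense subset of $A$ and continuity.
\end{proof}

\section{Comparison with a Gaussian Field}\label{s:gauss}

Let $(\eta(x))_{x\ne o}$ be centred Gaussian with covariance $\Gamma$. By \eqref{e:green} this extends the definition in the introduction. For a finite set $Y\subset M\setminus\{o\}$ put
\[
\Phi(Y,s):=\Pp\big(\eta(y)\le s\sqrt{\kappa(y)}\text{ for all }y\in Y\big).
\]

\subsection{The main estimate}
Fix an integer $m\ge1$. In this subsection $N$ is an integer larger than a constant depending only on $m$. We take $R>0$ and a non-empty set $Y\subset M\setminus\{o\}$ with
\begin{equation}\label{e:adm}
|Y|\le N^m,\qquad \max_{y\in Y}\kappa(y)\le N^{-6m-12}R.
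\end{equation}
Define
\[
Z_y(r):=\frac{\ell_r(y)-r}{\sqrt{R\kappa(y)}},\qquad Z^*(r):=\max_{y\in Y}Z_y(r).
\]
Let $W$ be an independent Brownian motion in $\R^Y$ with the same covariance as $Z$, and let $W^*:=\max_yW_y$. Thus $\Pp(W^*(r)\le s)=\Phi(Y,s\sqrt{R/r})$.

\begin{lemma}\label{l:lind}
There is an absolute constant $C$ such that, for $r\in[R,2R]$ and $s\in\R$,
\[
\Pp(Z^*(r)\le s)\le C\big(\Pp(W^*(r)\le s+2/N)+e^{-N}\big).
\]
The same holds with $Z^*$ and $W^*$ interchanged.
\end{lemma}

\begin{proof}
Let $n:=|Y|$, $K:=N^2$ and
\[
f(z):=\prod_{y\in Y}\big(1+e^{K(z_y-s-1/N)}\big)^{-1}.
\]
Then $0<f\le1$. Also $f\ge1/2$ if $\max z_y\le s$, and $f\le e^{-N}$ if $\max z_y>s+2/N$. So it is enough to show that the ratio of $\Ee f(Z(r))$ and $\Ee f(W(r))$ lies between two absolute positive constants.

Write $|\cdot|$ for the $\ell^1$ norm. The first three derivatives of $\log(1+e^t)$ are bounded by $1$. So for $i\le3$, the $i$-th derivative of $t\mapsto\log f(z+t\xi)$ is bounded by $(K|\xi|)^i$. Taylor's formula gives
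\begin{equation}\label{e:taylor}
\Big|f(z+\xi)-f(z)-\xi\cdot\nabla f(z)-\tfrac12\xi\cdot\nabla^2f(z)\xi\Big|\le K^3|\xi|^3e^{K|\xi|}f(z).
\end{equation}
Let $\nu$ be the L\'evy measure of $Z$, and let $\eps:=N^{-3m-6}$. By \eqref{e:mom} and \eqref{e:adm}, for $k\ge3$,
\[
\int|\xi|^k\,\nu(d\xi)\le n^{k-1}\sum_{y\in Y}\frac{k!\,\kappa(y)^{k-1}}{(R\kappa(y))^{k/2}}\le\frac{k!\,n^k\eps^{k-2}}{R}.
\]
Since $K^3n^3\eps\le1$ and $Kn\eps\le N^{-6}$, summing the exponential series yields
\begin{equation}\label{e:third}
\int K^3|\xi|^3e^{K|\xi|}\,\nu(d\xi)\le\frac{6K^3n^3\eps}{R(1-Kn\eps)^4}\le\frac7R.
\end{equation}
Now put $J(t):=\Ee f(Z(t)+W(r-t))$ for $0\le t\le r$. The difference of the generators of $Z$ and $W$, applied to $f$, is the $\nu$-integral of the expression inside the absolute value in \eqref{e:taylor}. Hence $|J'|\le7J/R$ by \eqref{e:third}, and $e^{-14}\le J(r)/J(0)\le e^{14}$.
\end{proof}

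For $A\subset M$ define the event
\[
E(R,A):=\big\{\F(t)\cap A\ne\emptyset\text{ for some }r\in(R,2R]\text{ and }t\in[\tau(r-),\tau(r)]\big\}.
\]

\begin{proposition}\label{p:block}
Let $o\in A$, $w>w_o(A)$ and $w^2\ge h(o)$. If $Y$ satisfies \eqref{e:adm} and $\min_{y\in Y}\kappa(y)\ge N^4w^2$, then
\[
\Pp(E(R,A))\le CN^3\Phi(Y,5/N)+Ce^{-N/2}.
\]
\end{proposition}

\begin{proof}
Note that $w^2\le N^{-22}R$. Apply \eqref{e:up} to $\ell_r(o)$ with $u=2R$ and $v=N$; this is needed only in case (D). Then apply Proposition \ref{p:chain} with $u=3R$ and $v=N$. Outside an event of probability $6e^{-N}$ we obtain
\[
\sup_{x\in A}\ell_r(x)\le r+49w\sqrt{RN}\qquad\text{for all }r\le2R.
\]
Suppose that this holds and that $x\in\F(t)\cap A$, with $r,t$ as in $E(R,A)$. For $y\in Y$ and $N>49^2$,
\[
\ell_{r-}(y)\le L^y_t\le L^x_t\le\ell_r(x)<r+Nw\sqrt R\le r+N^{-1}\sqrt{R\kappa(y)}.
\]
So $Z^*(r')\le1/N$ for some $r'\in[R,2R]$.

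Let $r_i:=R(1+iN^{-3})$ for $0\le i\le N^3$. By \eqref{e:low} with $u=RN^{-3}$ and $v=N$, outside an event of probability $N^{m+3}e^{-N}$ we have
\[
Z_y(r)\ge Z_y(r_i)-2/N\qquad\text{for all }y\in Y,\ i<N^3,\ r\in[r_i,r_{i+1}].
\]
It follows that $Z^*(r_i)\le3/N$ for some $i<N^3$. By Lemma \ref{l:lind}, each of these $N^3$ events has probability at most $C(\Phi(Y,5/N)+e^{-N})$.
\end{proof}

\subsection{Bounds for the Gaussian probability}

\begin{lemma}\label{l:lac}
For each $\rho>1/2$ there are $Q>1$ and $s>0$ with the following property. If $x_1,\dots,x_n\ne o$ and $\kappa(x_{j+1})\ge Q\kappa(x_j)$ for all $j<n$, then $\Phi(\{x_1,\dots,x_n\},s)\le\rho^n$.
\end{lemma}

\begin{proof}
Let $\xi_j:=\eta(x_j)/\Gamma(x_j,x_j)^{1/2}$. By Lemma \ref{l:cov}, the event in question implies $\max\xi_j\le s$, and $0\le\Ee\xi_i\xi_j\le2Q^{-|i-j|/2}$. The eigenvalues of the covariance matrix of $\xi$ therefore lie in $[1-\delta,1+\delta]$, where $\delta:=4/(\sqrt Q-1)$. If $\delta<1$, the density of $\xi$ is at most $((1+\delta)/(1-\delta))^{n/2}$ times the $N(0,(1+\delta)I)$ density. Hence
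\[
\Pp(\max\xi_j\le s)\le\Big(\frac{1+\delta}{1-\delta}\Big)^{n/2}\Big(\frac12+s\Big)^n .
\]
Take $Q$ large and $s$ small.
\end{proof}

We shall use three standard facts.

First, Slepian's lemma: of two centred Gaussian vectors with the same variances, the one with smaller covariances is less likely to have all coordinates below given levels.

Second, for a standard linear Brownian motion $V$,
\begin{equation}\label{e:arcsin}
\Pp(V\le0\text{ on }[1,e^T])=\pi^{-1}\arcsin(e^{-T/2})\le e^{-T/2}.
\end{equation}

Third, let $\varphi$ belong to the Cameron--Martin space of a centred Gaussian process $\xi$, with $\|\varphi\|^2\le C_1/N$. The Cameron--Martin formula and H\"older's inequality with exponent $1+1/N$ give, for measurable $D$,
\begin{equation}\label{e:shift}
\Pp(\xi\in D+\varphi)\le e^{C_1/2}\,\Pp(\xi\in D)^{N/(N+1)}\le e^{1+C_1/2}\big(\Pp(\xi\in D)+e^{-N}\big).
\end{equation}

\begin{lemma}\label{l:dense}
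Let $\K$ and $\mu$ be as in Theorem $\ref{t:main}(2)$, and let $N$ be large. If $s\ge N^4$ and $2\le T\le N$, there is a set $Y$ with $|Y|\le N^4$, with $s\le\kappa\le se^T$ on $Y$, and with $\Phi(Y,5/N)\le Ce^{-T/2}$.
\end{lemma}

\begin{proof}
Let $n:=\lfloor TN^3\rfloor$. For $1\le j\le n$ the interval $[se^{(j-1)/N^3},se^{j/N^3})$ has length at least $N$, so it contains a value $\kappa(x_j)$. Put $Y:=\{x_1,\dots,x_n\}$ and $t_j:=\log\kappa(x_j)$. Then $0<t_{j+1}-t_j\le2N^{-3}$ and $t_n-t_1\ge T-1$.

With independent standard normal variables $\zeta_j$, set
\[
\xi_j:=\frac{\eta(x_j)+\sqrt{h(x_j)}\,\zeta_j}{\sqrt{2\kappa(x_j)}}.
\]
By Lemma \ref{l:cov}, $\Ee\xi_j^2=1$ and $\Ee\xi_i\xi_j\le e^{-|t_i-t_j|/2}$. The last expression is the covariance of the stationary process $U(t):=e^{-t/2}V(e^t)$. Since $h$ is bounded and $\kappa(x_j)\ge N^4$, the term containing $\zeta_j$ exceeds $1/N$ with probability at most $e^{-cN^2}$. Slepian's lemma gives
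\[
\Phi(Y,5/N)\le\Pp\big(U(t_j)\le5/N\text{ for all }j\big)+ne^{-cN^2}.
\]
We can write $U(t_j+t)=e^{-t/2}(U(t_j)+V_j(e^t-1))$ with a Brownian motion $V_j$. The probability that $V_j$ exceeds $3/N$ before time $3N^{-3}$ is at most $e^{-3N/2}$. By stationarity,
\[
\Phi(Y,5/N)\le\Pp\big(V(t)\le8N^{-1}\sqrt t\text{ on }[1,e^{T-1}]\big)+Ce^{-N}.
\]
On $[0,e^{T-1}]$ the function $\varphi(t):=8N^{-1}(t\wedge\sqrt t)$ satisfies $\|\varphi\|^2\le64/N$. Now \eqref{e:shift} and \eqref{e:arcsin} finish the proof.
\end{proof}

\section{Transience and the Universal Rate of Escape}\label{s:trans}

From now on put
\[
N_k:=\lceil(\log k)^3\rceil.
\]
Powers of $N_k$ are $k^{o(1)}$, and $e^{-N_k/2}$ decays faster than every power of $k$.

Each $t>\tau(2^k)$ lies in $[\tau(r-),\tau(r)]$ for some $r>2^k$, and then $L^o_t\le\ell_r(o)$. Also $\ell_r(o)/r\to1$ a.s. So for increasing sets $A_r$, the Borel--Cantelli lemma gives
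\begin{equation}\label{e:BC}
\sum_k\Pp\big(E(2^k,A_{2^{k+2}})\big)<\infty\ \Longrightarrow\ \text{a.s. }\F(t)\cap A_{L^o_t}=\emptyset\text{ for all large }t.
\end{equation}

\begin{proof}[Proof of Theorem $\ref{t:main}$]
The assertions about $\theta=2$ and $\gamma=2$ are proved in Examples \ref{x:star} and \ref{x:half}.

(1) We may assume that $o\in A$ and $\theta>1$. Fix $w>w_o(A)\vee h(o)^{1/2}$ and $\theta<\theta_1<\theta_2<2$. Let $Q$ be given by Lemma \ref{l:lac} for $\rho=1/\theta_2$. Starting from a point $x_1$ with $\kappa(x_1)$ large, we can choose $x_2,x_3,\dots$ such that
\[
Q\kappa(x_j)\le\kappa(x_{j+1})\le(Q\kappa(x_j))^\theta\le\kappa(x_j)^{\theta_1}.
\]
Let $Y_k$ consist of the points $x_j$ with
\[
\sqrt{\log k}\le j\le\frac{\log k}{\log\theta_1}-\sqrt{\log k}.
\]
For large $k$ these points satisfy $\kappa(x_j)\ge Q^{j-1}\ge N_k^4w^2$ and $\log\kappa(x_j)\le\theta_1^j\log\kappa(x_1)=o(k)$. So Proposition \ref{p:block} applies with $m=1$, $R=2^k$ and $N=N_k$. Together with Lemma \ref{l:lac} it gives
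\[
\Pp(E(2^k,A))\le CN_k^3\theta_2^{-|Y_k|}+Ce^{-N_k/2}=k^{-\log\theta_2/\log\theta_1+o(1)}.
\]
This is summable, and we conclude by \eqref{e:BC}.

(2) Let $R=2^k$ and $N=N_k$. Choose $w^2=CRk^{-\gamma}$ with $C$ so large that $w>w_o(A_{4R})$. Put $s:=N^4w^2$, and define $T$ by $se^T=N^{-36}R$. Then $T=(\gamma+o(1))\log k$. For large $k$, Lemma \ref{l:dense} provides a set $Y$ to which Proposition \ref{p:block} applies with $m=4$. Hence
\[
\Pp(E(R,A_{4R}))\le CN^3e^{-T/2}+Ce^{-N/2}=k^{-\gamma/2+o(1)},
\]
and \eqref{e:BC} applies because $\gamma>2$.

(3) Fix $R>0$, and take $Q$ from Lemma \ref{l:lac} for $\rho=3/4$. For every large $N$ there are points $x_1,\dots,x_N\ne o$ with $\kappa(x_{j+1})\ge Q\kappa(x_j)$ and $\kappa(x_N)\le N^{-18}R$. Since $w_o(\{o\})=h(o)=0$, we may take $w$ in Proposition \ref{p:block} as small as we wish. Thus
\[
\Pp(E(R,\{o\}))\le CN^3(3/4)^N+Ce^{-N/2}\to0\qquad(N\to\infty).
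\]
Take the union over $R=2^k$, $k\in\Z$, and recall that $L^o_t>0$ for all $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t:graph}$]
Suppose first that the graph is recurrent. If $x,y$ are neighbours, then $1/\kappa(x,y)=\nn_x(\text{hit }y)\ge\mu(x)\Pp^x(X_1=y)\ge1$. Let $o=x_0,x_1,\dots$ be an infinite simple path. The measure $\nn$ is finite and each excursion visits finitely many vertices, so $1/\kappa(x_j)=\nn(\text{hit }x_j)\to0$. Since $|\kappa(x_{j+1})-\kappa(x_j)|\le1$, the set $\K$ meets $[s,s+1]$ for every $s\ge0$. So parts (1) and (2) of Theorem \ref{t:main} apply, and the former gives $d(o,\F(n))\to\infty$.

For a finite set $A\ni o$, take $A_n=A$ in the definition of $w_o(A)$ as soon as this is permitted, and $A_n=\{o\}$ before. This gives $w_o(A)^2\le C(\max_A\kappa)\log|A|$. If the degrees are bounded, it follows that $w_o(B(o,s))^2\le Cs^2$. Assertion (2) is now Theorem \ref{t:main}(2) for the balls of radius $r^{1/2}(\log r)^{-\gamma}$.

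Finally, let the graph be transient with degrees at most $\Delta$. At any time, the next $2i$ steps go back and forth along one edge with conditional probability at least $\Delta^{-2i}$. So $\max_xL^x_n\to\infty$ a.s., while each $L^x_n$ stays bounded.
\end{proof}

The first paragraph of this proof does not use reversibility. It applies equally to simple random walk on an infinite, connected, locally finite, recurrent Eulerian directed graph.

\section{The Escape Exponent on $\alpha$-Sets}\label{s:frac}

Assumption \ref{a:hk} is in force throughout this section. We write
\[
H:=\beta-\alpha,\qquad |x|:=d(o,x),\qquad S(a,b):=\{x:a\le|x|\le b\}.
\]
The next proposition is proved in Appendix \ref{s:app}. For symmetric jump processes, sharper forms of part (2) are contained in the laws of the iterated logarithm of \cite{KKW}.

\begin{proposition}\label{p:hk}
The process $X$ is of type {\rm(C)}, $\F(t)$ is non-empty, and the following hold.
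\begin{itemize}
\item[(1)] For all $x,y\in M$ and $s>0$,
\[
\kappa(x,y)\asymp d(x,y)^H,\quad w_y(B(y,s))^2\le Cs^H,\quad \nn(\text{leave }B(o,s))\le Cs^{-H}.
\]
\item[(2)] For each $\delta>0$, a.s. for all large $t$,
\[
L^o_t\le t^{H/\beta}(\log t)^{\delta},\qquad \max_xL^x_t\ge t^{H/\beta}(\log t)^{-\delta}.
\]
\end{itemize}
\end{proposition}

\subsection{The persistence exponents}
The strong Markov property gives $G(x,x)-G(y,x)\le\kappa(x,y)$. So \eqref{e:green} implies $\Ee(\eta(x)-\eta(y))^2\le4\kappa(x,y)$. By Dudley's entropy bound and Gaussian concentration, $\eta$ has a continuous version, and
\begin{equation}\label{e:osc}
\Pp\Big(\sup_{x\in B(y,s)}|\eta(x)-\eta(y)|>Cs^{H/2}\sqrt v\Big)\le e^{-v},\qquad v\ge1.
\end{equation}
For $0<\delta\le1/4$, a \emph{$\delta$-net} of $S(a,b)$ will mean a set $Y\subset S(a,b)$ such that the balls $B(y,\delta|y|)$, $y\in Y$, cover $S(a,b)$, and
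\[
|Y|\le C\delta^{-\alpha}(1+\log(b/a)).
\]
One is obtained by taking a maximal separated set in each dyadic annulus.

\begin{proof}[Proof of Theorem $\ref{t:frac}(1)$]
The function $\kappa(\cdot)$ is continuous and unbounded on the connected space $M$. By Proposition \ref{p:hk}, it takes on $S(a,b)$ every value in $[Ca^H,cb^H]$. Lemma \ref{l:cov} and Slepian's lemma let us compare $\eta(x)$ with $\sqrt2\,V(\kappa(x))$. So \eqref{e:arcsin} gives $q(a,b)\le C(a/b)^{H/2}$, and $\chi_-\ge H/2$.

Since $\Gamma\ge0$, Slepian's lemma also gives
\begin{equation}\label{e:prod}
\Pp(\eta\le0\text{ on }S_1\cup S_2)\ge\Pp(\eta\le0\text{ on }S_1)\,\Pp(\eta\le0\text{ on }S_2).
\end{equation}
We have $\Pp(\eta(y)\le-\sqrt{\kappa(y)})>1/5$. By \eqref{e:osc}, for a small fixed $\delta$, the field is non-positive on $B(y,\delta|y|)$ with probability at least $1/10$. Using a $\delta$-net and \eqref{e:prod} we get $q(a,b)\ge c(a/b)^C$, so $\chi_+<\infty$.

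In the self-similar case $\Gamma(\psi x,\psi y)=\lambda^H\Gamma(x,y)$, whence $q(\lambda a,\lambda b)=q(a,b)$. By \eqref{e:prod}, the sequence $-\log q(1,\lambda^i)$ is subadditive. Fekete's lemma and the monotonicity of $q$ in the annulus give $\chi_-=\chi_+$.
\end{proof}

For the rest of this section let $m:=\lceil4\alpha/H\rceil+1$ and $\delta_N:=N^{-4/H}$.

\begin{lemma}\label{l:net}
Let $N$ be large, $1\le\log(b/a)\le\sqrt N$, and let $Y$ be a $\delta_N$-net of $S(a,b)$. Then $|Y|\le N^m$, and
\[
\Phi(Y,5/N)\le C\big(q(a,b)+e^{-N}\big),\qquad q(a,b)\le C\big(\Phi(Y,-5/N)+e^{-N}\big).
\]
\end{lemma}

\begin{proof}
The bound on $|Y|$ is immediate. Apply \eqref{e:osc} with $v=2N$ to the balls $B(y,\delta_N|y|)$, $y\in Y$. Outside an event of probability $e^{-N}$, we have $|\eta-\eta(y)|\le\sqrt{\kappa(y)}/N$ on each of them. Hence
\[
\Phi(Y,5/N)\le\Pp\big(\eta\le C\sqrt\kappa/N\text{ on }S(a,b)\big)+e^{-N}.
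\]
By \eqref{e:shift}, both inequalities follow if we find a Cameron--Martin function $\varphi$ with $\varphi\ge c\sqrt\kappa$ on $S(a,b)$ and $\|\varphi\|^2\le CN$: we then shift by a large constant times $\varphi/N$.

For a small fixed $\delta$ and $x\in B(y,\delta|y|)$,
\[
2\Gamma(x,y)\ge\Gamma(y,y)-\Ee(\eta(x)-\eta(y))^2\ge\kappa(y).
\]
Let $Y_0$ be a $\delta$-net of $S(a,b)$, and put $\varphi:=\sum_{y\in Y_0}\Gamma(\cdot,y)/\sqrt{\kappa(y)}$. All terms are non-negative, so $\varphi\ge c\sqrt\kappa$ on $S(a,b)$. Each term has norm $\sqrt2$, so $\|\varphi\|\le\sqrt2|Y_0|\le C\sqrt N$.
\end{proof}

Given $R$ and $N$, define $b(R,N):=(c_0N^{-6m-12}R)^{1/H}$. The constant $c_0$ is chosen so that $\kappa(x)\le N^{-6m-12}R$ whenever $|x|\le b(R,N)$.

\subsection{Lower bound for the distance}\label{s:esc}
We prove the first case of Theorem \ref{t:frac}(2). It suffices to show, for every $\gamma>1/\chi_-$, that a.s. $\F(t)$ eventually misses
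\[
B_t:=B\big(o,t^{1/\beta}(\log t)^{-\gamma}\big).
\]
Choose $\gamma_1\in(1/\chi_-,\gamma)$, and let $A_r:=B(o,r^{1/H}(\log r)^{-\gamma_1})$ for large $r$. Take $R=2^k$ and $N=N_k$. With suitable constants, $w^2:=CRk^{-H\gamma_1}$ exceeds $w_o(A_{4R})^2$, and $\kappa(x)\ge N^4w^2$ for $|x|\ge a:=(CN^4w^2)^{1/H}$. For $b=b(R,N)$ we have $\log(b/a)=(\gamma_1+o(1))\log k$. Proposition \ref{p:block} and Lemma \ref{l:net} give
\[
\Pp(E(R,A_{4R}))\le CN^3q(a,b)+Ce^{-N/2}\le k^{-\gamma_1\chi_-+o(1)}.
\]
By \eqref{e:BC}, a.s. $\F(t)$ misses $A_{L^o_t}$ for all large $t$.

Let $\delta:=H(\gamma-\gamma_1)/2$. If $t$ is large and $L^o_t\ge t^{H/\beta}(\log t)^{-\delta}$, then $B_t\subset A_{L^o_t}$, and we are done.

For the remaining times $t\in[2^k,2^{k+1}]$, apply Proposition \ref{p:chain} with
\[
A=B(o,C2^{k/\beta}k^{-\gamma}),\qquad u=C2^{kH/\beta}k^{-\delta},\qquad v=2\log k.
\]
Its hypothesis holds for large $k$ because $\delta<H\gamma$. By the Borel--Cantelli lemma, a.s. $\sup_{x\in B_t}L^x_t\le Ct^{H/\beta}(\log t)^{-\delta}$ at all such large times. By Proposition \ref{p:hk}(2), used with $\delta/2$, this is less than $\max_xL^x_t$. So $\F(t)$ again misses $B_t$. \qed

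\subsection{Upper bound for the distance}

\begin{lemma}\label{l:ret}
Let $N$ be large, $R>0$, $b=b(R,N)$ and $1\le\log(b/a)\le\sqrt N$. Then
\[
\Pp\Big(\sup_{|x|\ge a}\ell_R(x)\le R-cN^{-1}\sqrt{Ra^H}\Big)\ge N^{-C}\big(q(a,b)-Ce^{-N}\big).
\]
\end{lemma}

\begin{proof}
We treat three regions separately.

Let $Y$ be a $\delta_N$-net of $S(a,b)$. Lemmas \ref{l:net} and \ref{l:lind} give $\Pp(Z^*(R)\le-3/N)\ge cq(a,b)-Ce^{-N}$. Apply Proposition \ref{p:chain} to each ball $B(y,\delta_N|y|)$, with $u=R$, $v=2N$ and $w^2=CN^{-4}\kappa(y)$. For large $N$ we have $25w\sqrt{uv}\le\sqrt{R\kappa(y)}/N$. Hence
\begin{equation}\label{e:inner}
\Pp\Big(\sup_{S(a,b)}\ell_R\le R-cN^{-1}\sqrt{Ra^H}\Big)\ge cq(a,b)-Ce^{-N}.
\end{equation}

Next let $b':=(c_1R)^{1/H}$ and $y\in S(b,b')$. By \eqref{e:mom}, the error in the Berry--Esseen theorem for $\ell_R(y)$ is at most $C\sqrt{\kappa(y)/R}$. So if the constant $c_1$ is small, then $\kappa(y)\le R$ and
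\[
\Pp\big(\ell_R(y)\le R-2\sqrt{R\kappa(y)}\big)\ge1/20.
\]
Proposition \ref{p:chain} with $u=R$ and $v=6$ now gives, for a small fixed $\delta$,
\begin{equation}\label{e:mid}
\Pp\Big(\sup_{B(y,\delta|y|)}\ell_R\le R-\sqrt{R\kappa(y)}\Big)\ge1/40.
\end{equation}
We use \eqref{e:mid} for the at most $C\log N$ points of a $\delta$-net of $S(b,b')$.

Finally, with probability at least $e^{-C/c_1}$, no excursion with index in $[0,R]$ leaves $B(o,b')$. In that case $\ell_R(x)=0$ for $|x|>b'$.

All these events are decreasing in the Poisson point process of excursions; by continuity, the suprema may be taken over countable sets. By the Harris--FKG inequality \cite[Theorem 20.4]{LP}, the probability of their intersection is at least the product of their probabilities.
\end{proof}

We now prove the second case of Theorem \ref{t:frac}(2). We may assume $\gamma>0$. Choose $\gamma<\gamma_1<1/\chi_+$, and put
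\[
r_k:=(k!)^5,\qquad R_k:=r_k-r_{k-1},\qquad a_k:=R_k^{1/H}k^{-\gamma_1}.
\]
Apply Lemma \ref{l:ret} with $R_k$, $N_k$ and $a_k$. Here $\log(b/a_k)=(\gamma_1+o(1))\log k$. Moreover $H\gamma_1/2<1$ by Theorem \ref{t:frac}(1). So for large $k$,
\[
\Pp\Big(\sup_{|x|\ge a_k}\big(\ell_{r_k}(x)-\ell_{r_{k-1}}(x)\big)\le r_k-r_k/k\Big)\ge k^{-\gamma_1\chi_+-o(1)}\ge1/k.
\]
These events are independent, so a.s. infinitely many of them occur.

The earlier excursions contribute little. Let $r=r_{k-1}$ and $s^H=k^2r$. With probability at least $1-Ck^{-2}$, no excursion with index in $[0,r]$ leaves $B(o,s)$. Apply Proposition \ref{p:chain} to $B(o,2s)$ with $u=k^3r/2$ and $v=2\log k$. It follows that a.s., for large $k$,
\[
\sup_x\ell_{r_{k-1}}(x)\le k^3r_{k-1}=r_k/k^2.
\]

Thus, for infinitely many $k$, at time $t_k:=\tau(r_k)$ every point with $|x|\ge a_k$ has local time less than $r_k=L^o_{t_k}$. For these $k$ we have $\F(t_k)\subset B(o,a_k)$. Proposition \ref{p:hk}(2) gives $t_k^{H/\beta}\ge cr_k(\log r_k)^{-\delta}$ for large $k$. Since $t^{1/\beta}(\log t)^{-\gamma}$ is eventually increasing and $\log r_k=k^{1+o(1)}$,
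\[
t_k^{1/\beta}(\log t_k)^{-\gamma}\ge r_k^{1/H}k^{-\gamma-\delta/H-o(1)}.
\]
If $\delta<H(\gamma_1-\gamma)$, the ratio of $a_k$ to the right side tends to $0$. This completes the proof of Theorem \ref{t:frac}. \qed

\section{Examples: Sharpness of the Conditions}\label{s:ex}

\begin{example}\label{x:star}
\emph{Theorem $\ref{t:main}(1)$ fails for $\theta=2$.} Let $\kappa_n:=\exp(2^n)$. Consider the continuous time chain on $\Z_+$ which jumps from $0$ to $n$, and from $n$ to $0$, at rate $1/\kappa_n$ for each $n\ge1$. Counting measure is invariant, the local times are the occupation times, and $\kappa(n)=\kappa_n$ for $o=0$. So $\K$ meets $[s,s^2]$ for all large $s$. We show that a.s. $\F(t)=\{0\}$ at arbitrarily large times. Note that the processes $\ell_\cdot(j)$, $j\ge1$, are independent.

For large $n$ put
\[
r_{n,i}:=\kappa_n^{3/2}n^{6i},\qquad 0\le i\le I_n:=\lfloor2^n/(24\log n)\rfloor,
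\]
so that $r_{n,i}\le\kappa_n^{7/4}$. For $1\le i\le I_n$ write $r=r_{n,i}$ and $r'=r_{n,i-1}$. Let $D_{n,i}$ be the event that
\[
\ell_r(j)-\ell_{r'}(j)<r-r'-n^{-1}\sqrt{r\kappa_j}\qquad\text{for }1\le j\le n.
\]
By the Berry--Esseen theorem, $\Pp(D_{n,i})\ge(1/2-C/n)^n\ge c2^{-n}$. These events are independent, and $\sum_nI_n2^{-n}=\infty$. So infinitely many of them occur.

By \eqref{e:up} with $v=n^2/5$, the inequality
\[
\ell_{r'}(j)\le r'+n^2\sqrt{r'\kappa_j}=r'+n^{-1}\sqrt{r\kappa_j}
\]
fails for some $j\le n$ and $i\le I_n$ with probability at most $n2^ne^{-n^2/5}$. Some $j>n$ is visited before $\tau(\kappa_n^{7/4})$ with probability at most $2\kappa_n^{-1/4}$. Both bounds are summable in $n$. Hence, for infinitely many $r=r_{n,i}$, we have $\ell_r(j)<r=\ell_r(0)$ for all $j\ge1$.
\end{example}

\begin{example}\label{x:half}
\emph{Theorem $\ref{t:main}(2)$ fails for $\gamma=2$.} Consider simple random walk on $\Z_+$ with $o=0$ and $\mu=\deg$. Here $\kappa(x,y)=|x-y|$, so the sets $A_r:=\Z_+\cap[0,r(\log r)^{-2}]$, for large $r$, satisfy $w_o(A_r)^2\le Cr(\log r)^{-2}$.

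Let $r_k:=(k!)^5$, $R:=r_k-r_{k-1}$, $j:=\lfloor r_k(\log r_k)^{-2}\rfloor$ and $a:=\sqrt{jR}$. Let $U_x$ count the steps from $x$ to $x+1$ in the excursions numbered $r_{k-1}+1,\dots,r_k$. It is classical that $(U_x)$ is a critical geometric Galton--Watson process with $U_0=R$. These excursions give local time $(U_{x-1}+U_x)/2$ to each $x\ge1$.

The variable $U_j$ is a sum of $R$ i.i.d. terms with mean $1$, variance $2j$ and third moment $O(j^2)$. So $\Pp(U_j\le R-2a)\ge c$ for large $k$, by the Berry--Esseen theorem. The maximal inequality for the non-negative martingale $U$ then gives
\[
\Pp\Big(\sup_{x\ge j}U_x\le R-a\Big)\ge\frac{ca}{R}\ge\frac{c}{k\log k}.
\]
These events are independent, so infinitely many of them occur. By the same maximal inequality and the Borel--Cantelli lemma, for large $k$ the first $r_{k-1}$ excursions give each site local time at most $k^2r_{k-1}<a$. So for infinitely many $k$, at the time $t$ of the $r_k$-th return to $0$, we have $\F(t)\subset A_{r_k}=A_{L^o_t}$.
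\end{example}

\begin{example}
\emph{Division by the degree is needed in Theorem $\ref{t:graph}$.} Attach one extra leaf to $\Z$ at $0$. Of the first $r$ excursions, about $r/3$ go in each of the three directions. On each half-line, the Galton--Watson process of outward steps stays below $r/2$ with probability at least $1/3-o(1)$. So at the $r$-th return, $0$ has more visits than any other vertex with probability at least $1/9-o(1)$. By the Hewitt--Savage law, a.s. this happens for infinitely many $r$.
\end{example}

\appendix
\section{Some Consequences of the Heat Kernel Bounds}\label{s:app}

\begin{proof}[Proof of Proposition $\ref{p:hk}$]
The resolvent density $G_\lambda(x,y):=\int_0^\infty e^{-\lambda t}p(t,x,y)\,dt$ is continuous and symmetric. It satisfies
\begin{equation}\label{e:res}
G_\lambda(x,y)\asymp\lambda^{-H/\beta}\qquad\text{if }\lambda d(x,y)^\beta\le1.
\end{equation}
By \cite[Section 3.6]{MR}, each point is regular for itself, and there are local times with
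\[
\Ee^x\int_0^\infty e^{-\lambda t}\,dL^y_t=G_\lambda(x,y),\qquad \Ee^xe^{-\lambda T_y}=\frac{G_\lambda(x,y)}{G_\lambda(y,y)}.
\]
Thus $\Ee^xL^x_t=\int_0^tp(s,x,x)\,ds\asymp t^{H/\beta}$. The Markov property gives $\Ee^x(L^x_t)^k\le k!(\Ee^xL^x_t)^k$. By the Paley--Zygmund and Markov inequalities,
\begin{equation}\label{e:PZ}
\Pp^x(L^x_t\ge ct^{H/\beta})\ge1/8,\qquad \Pp^x(L^x_t\ge Cvt^{H/\beta})\le2e^{-v}.
\end{equation}

Since $\Ee^xL^x_\infty=\infty$, each point is recurrent. As $\Pp^x(T_y<\infty)>0$, this probability equals $1$. The compensation formula for excursions and symmetry give
\[
\nn_x(L^y)=\lim_{\lambda\downarrow0}\frac{G_\lambda(x,y)}{G_\lambda(x,x)}=\lim_{\lambda\downarrow0}\Ee^ye^{-\lambda T_x}=1.
\]
So these local times satisfy \eqref{e:norm}.

Let $\zeta$ be an independent exponential time of rate $\lambda=d(x,y)^{-\beta}$. By \eqref{e:res}, for every $s>0$,
\[
c\le\Pp^x(T_y\le\zeta)\le\Pp^x(L^x_{T_y}\le s)+\Pp^x(L^x_\zeta>s)\le\frac{s}{\kappa(x,y)}+\frac{G_\lambda(x,x)}{s}.
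\]
Taking $s=2G_\lambda(x,x)/c$ gives $\kappa(x,y)\le Cd(x,y)^H$.

Let $\sigma$ be the exit time from $B(x,s)$. Integrating the heat kernel bound gives $\Pp^z(d(z,X_t)\ge s/2)\le Cts^{-\beta}$ for all $z$ and $t$. Conservativeness and the strong Markov property then give $\Pp^x(\sigma\le t)\le Cts^{-\beta}$, as in \cite[proof of Theorem 3.1]{KKW}. Take $t$ to be a small multiple of $s^\beta$ and use \eqref{e:PZ}. We obtain $\Ee^xL^x_\sigma\ge cs^H$. The left side equals $1/\nn_x(\text{leave }B(x,s))$, and for $s=d(x,y)$ it is at most $\kappa(x,y)$. This proves the first and third estimates in (1).

By the volume bounds, for $n\ge1$ the ball $B(y,s)$ has a $Cs2^{-2^n/\alpha}$-dense subset with at most $2^{2^n}$ points. Using these subsets as $A_n$ gives the second estimate in (1).

For joint continuity we argue as in \cite[Section 4.2]{KKW}. The strong Markov property gives $G_1(x,x)-G_1(y,x)\le\kappa(x,y)\le Cd(x,y)^H$. So the centred Gaussian field with covariance $G_1$ is continuous, by Dudley's criterion. For a strongly symmetric process with continuous resolvent density, this implies that the local times have a jointly continuous version \cite[Theorem 9.4.1]{MR}. Hence $X$ is of type (C). The continuous function $x\mapsto L^x_t$ has compact support, so $\F(t)\ne\emptyset$.

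The first bound in (2) follows from \eqref{e:PZ} with $t=2^k$ and $v=2\log k$, the Borel--Cantelli lemma, and monotonicity in $t$. For the second, cut $[0,2^k]$ into $j=\lceil20\log k\rceil$ equal intervals. By \eqref{e:PZ}, during each interval the local time at its starting position grows by at least $c(2^k/j)^{H/\beta}$ with conditional probability at least $1/8$. Therefore
\[
\Pp\big(\max_xL^x_{2^k}<c(2^k/j)^{H/\beta}\big)\le(7/8)^j\le k^{-2},
\]
and we conclude in the same way.
\end{proof}

\end{document}
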